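\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{con}[equation]{Construction}

\newcommand{\co}{\colon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\smin}{\smallsetminus}
\newcommand{\ep}{\varepsilon}
\newcommand{\lpr}{_{\%}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
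\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bLA}{\mathbf{LA}}
\newcommand{\bGW}{\mathbf{GW}}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sW}{\mathcal W}

\begin{document}
\title{Structure spaces of manifolds and trace forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weiss and Williams determined the structure space of a compact topological manifold, in the concordance stable range, in terms of $L$-theory and algebraic $K$-theory. We give a short proof of their theorem. The comparison map sends a homotopy equivalence $f$ to the trace form of the sheaf of algebras $f_*\Sph$. Its connectivity follows from the stable parametrized $h$-cobordism theorem and the surgery classification by the five lemma.
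\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}
Let $M$ be a compact topological $m$-manifold. A \emph{structure} on $M$ is a homotopy equivalence $f\co N\to M$ from a compact $m$-manifold which restricts to a homeomorphism of the boundaries. Families of structures are classified by a space $\sS(M)$. We write $\sH(M)$ for the space of $h$-cobordisms on $M$, and $I=[0,1]$.

Let $\nu$ be the normal fibration of $M$. The Weiss--Williams spectrum $\Omega^m\bLA_\bullet(M,\nu,m)$ is the homotopy pullback of
\[ \Omega^m\bL_\bullet(M,\nu)\xrightarrow{\ \Xi\ }\bA(M,\nu,m)^{t\ZZ/2}\longleftarrow \bA(M,\nu,m)^{h\ZZ/2}. \]
Here $\bL_\bullet$ is quadratic $L$-theory, and $\bA$ is Waldhausen's $A$-theory with the duality involution given by $\nu$ and $m$. A subscript $\%$ indicates the fiber of assembly. The \emph{local degree} is the composite
\[ \pi_m\bLA_{\bullet\%}(M,\nu,m)\lra H^0(M,\partial M;\bL_\bullet(\ZZ))\lra L_0(\ZZ)^{\pi_0M}, \]
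where the middle group is Poincar\'e dual to the source of the $L$-theory assembly map. It vanishes on components of $M$ with nonempty boundary. We prove the main theorem of \cite{WW3}.

\begin{thm}\label{thm-main}
For $m\ge5$ there is a map $\varphi\co\sS(M)\to\Omega^{\infty+m}\bLA_{\bullet\%}(M,\nu,m)$ with the following properties.
\begin{itemize}
\item[(i)] It maps $\pi_0\sS(M)$ bijectively to the kernel of the local degree.
\item[(ii)] Let $f\co N\to M$ be a structure. Suppose that the stabilization maps $\Omega\sH(N\times I^j)\to\Omega\sH(N\times I^{j+1})$ are $k$-connected for all $j\ge0$. Then $\varphi$ is $(k+1)$-connected as a map from the component of $f$ to that of $\varphi(f)$.
\end{itemize}
\end{thm}

The manifold may have boundary, and need not be orientable or triangulable. We construct $\varphi$ afresh and do not compare it with the particular map built in \cite{WW3}.

The original proof descends from the controlled structure spaces of $M\times\RR^i$ for large $i$. It uses controlled surgery and controlled $h$-cobordism spaces. It also uses visible $L$-theory, with several excision theorems, and a Mather--Thurston theorem for stratified spaces. None of these occurs here, and no result of \cite{WW3} or \cite{DWW} is used. Like the original, our proof rests on surgery theory \cite{Ra} and on the stable parametrized $h$-cobordism theorem \cite{Wal,WJR}. These are stated in section~\ref{sec-proofs}. The remaining tools are standard manifold topology, the six operations on sheaves, and formal properties of $K$-theory and $L$-theory.

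\medskip
Several of the ideas have earlier sources. The closest is the work of Bartels, Efimov and Nikolaus, described in \cite{Harr}, which obtains $A$-theory assembly from a large category of completed cosheaves. Our category $\sP$ corresponds to its compact objects, and our functor $a$ to their assembly functor. Harr \cite{Harr} studies the kernel of that functor and attaches to a homotopy equivalence an object of the kernel, which represents its Whitehead torsion. Up to duality, this is the object on which we put a form. Their calculations use Efimov's theorems on continuous $K$-theory. We avoid these by proving excision directly for the small category, in a way that also covers $L$-theory.

The duality formalism of section~\ref{sec-suave} is that of Lu and Zheng \cite{LZ}; see also \cite{HM,LV}. The thickening functors come from \cite{KaS}, and approximation by constructible sheaves appears in \cite{GV}. Lemma~\ref{lem-homotopy} is analogous to Higson's homotopy invariance theorem \cite{Hi}. The identification of $\bLA$ with Grothendieck--Witt theory, and the reading of the Bott sequence in terms of manifolds with boundary, are taken from \cite{C2}. That paper also discusses the Weiss--Williams map from the viewpoint of cobordism categories. Induction along $M\times I^j$ goes back at least to Hatcher's spectral sequence \cite{Ha}.

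\section{Outline of proof}\label{sec-outline}
We shall construct a map of homotopy fiber sequences
\begin{equation}\label{eqn-ladder}
\begin{CD}
\sS(M\times I) @>>> \sH(M) @>{\text{top end}}>> \sS(M)\\
@VV\varphi V @VV\tau V @VV\varphi V\\
\Omega^\infty\bE_1 @>>> \Omega^\infty\bA\lpr @>\hyp>> \Omega^\infty\bE_0
\end{CD}
\end{equation}
where $\bE_j=\Omega^{m+j}\bLA_{\bullet\%}(M,\nu,m+j)$. The map $\tau$ is highly connected by the $h$-cobordism theorem. So a question about $\pi_i\sS(M)$ becomes one about $\pi_{i-1}\sS(M\times I)$, and eventually one about $\pi_0\sS(M\times I^i)$. Surgery theory answers that question.

For a structure $f\co N\to M$, the unit $\Sph\to f_*\Sph$ has a unique retraction $\tr$. The fiber of $\tr$ carries the nondegenerate form $(x,y)\mapsto\tr(xy)$, and this is $\varphi(f)$. Sections~\ref{sec-suave}--\ref{sec-kernel} show that such forms define points of $\Omega^\infty\bE_0$.

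\medskip
Categories are $\infty$-categories and $\hom$ denotes a mapping spectrum. A perfect symmetric bilinear functor on a stable category $\sC$ determines a \emph{quadratic} and a \emph{symmetric} Poincar\'e structure, by homotopy orbits and homotopy fixed points \cite{C1}. We need the following facts from \cite{C2}.
\begin{itemize}
\item[(H1)] The space of Poincar\'e objects maps naturally to $\Omega^\infty\bGW(\sC)$. There are natural fiber sequences
\begin{gather*}
\bK(\sC)_{h\ZZ/2}\xrightarrow{\ \hyp\ }\bGW(\sC)\lra\bL(\sC),\\
\bGW(\sC^{[-1]})\lra\bGW(\Met\sC)\lra\bGW(\sC).
\end{gather*}
Poincar\'e objects of $\Met\sC$ are Poincar\'e objects $x$ with a nullbordism $w\to x$. Sending these to $w$ gives $\bGW(\Met\sC)\simeq\bK(\sC)$ and turns the last map into $\hyp$.
\item[(H2)] Quadratic $L$-theory takes duality preserving Verdier sequences to fiber sequences, and it commutes with filtered colimits.
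\item[(H3)] Let $\Loc(X)$ be the category of local systems of spectra on $X$. Let $\Loc^f(X)$ be the stable subcategory generated by the objects $x_!\Sph$ for $x\in X$. An invertible $\nu\in\Loc(X)$ gives it the bilinear functor $\hom(\sL\boxtimes\sL',\Delta_!\nu)$. If $\nu$ has fibers $\Sph^{-m}$, then $\bGW$ of the quadratic structure is naturally $\Omega^m\bLA_\bullet(X,\nu,m)$.
\end{itemize}
In (H3), and throughout, the decoration is $h$. Allowing finitely dominated objects gives the decoration $p$ and does not change the target in theorem~\ref{thm-main}. Indeed the source of assembly stays the same, and by cofinality the map on $\bGW$ is injective on $\pi_0$ and bijective on higher homotopy groups \cite{C4}.

\section{Suave sheaves and duality}\label{sec-suave}
We use sheaves of spectra on locally compact metrizable spaces of finite dimension, with the six operations and the formula $\Sh(X\times Y)\simeq\Sh(X)\otimes\Sh(Y)$; see \cite{Vo,HM}. Equivalences are detected on stalks. For a locally closed set $A$, let $\Sph_A$ be the constant sheaf on $A$ extended by zero, and put $\sF_A=\sF\otimes\Sph_A$.

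Sheaves $\sF$ on $X\times B$ are the same as colimit preserving functors
\[ \Phi_\sF\co\Sh(X)\to\Sh(B),\qquad \Phi_\sF(\sG)=\pr_{B!}(\sF\otimes\pr_X^*\sG). \]
Exchanging $X$ and $B$ gives the transpose $\Phi_\sF^t$. A colimit preserving functor is \emph{strongly continuous} if its right adjoint preserves colimits. An example is $g^*$ for a proper map $g$.

\begin{defn}
Let $B$ be compact. A sheaf $\sF$ on $X\times B$ is \emph{suave} if it has compact support and $\Phi_\sF$ is strongly continuous. The suave sheaves form a category $\sP(X,B)$, written $\sP(X)$ when $B$ is a point.
\end{defn}

This category is stable and idempotent complete. It is essentially small, since strongly continuous functors preserve $\omega_1$-compact objects. The suave sheaves on a point are the finite spectra. If $\sF$ is supported in $Z\times B$ with $Z\subset X$ compact, then suaveness can be tested on $Z\times B$, because $\Sh(Z)\to\Sh(X)$ is fully faithful and preserves colimits.

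\begin{lem}\label{lem-operations}
Let $\sF\in\sP(X,B)$.
\begin{itemize}
\item[(i)] If $\Psi\co\Sh(B)\to\Sh(B')$ is strongly continuous, then $\Psi\Phi_\sF$ is given by a suave sheaf. In particular, base change in $B$ preserves suaveness.
\item[(ii)] If $g\co X\times B\to X'\times B$ is a map over $B$, then $g_!\sF$ is suave.
\item[(iii)] Let $Y$ be a retract over $B$ of $P\times B$, with $P$ a compact ENR. Then $g_*\Sph$ is suave for every map $g\co Y\to X\times B$ over $B$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is clear. In (ii) we may take $X$ compact. Let $g_1\co X\times B\to X'$ be the first component of $g$. Then $\Phi_{g_!\sF}=\Delta_B^*\circ(\Phi_\sF\otimes\id)\circ g_1^*$, and all three factors are strongly continuous. In (iii) we may take $P$ to be a closed manifold, since every compact ENR is a retract of one. The right adjoint of $\Gamma(P;-)$ is $\omega_P\otimes-$, so $\Sph_{P\times B}$ is suave by (i). If $r\co P\times B\to Y$ is the retraction, then $g_*\Sph$ is a retract of $(gr)_*\Sph$, and (ii) applies.
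\end{proof}

Put $\omega=\pr_B^!\Sph$. For a manifold $X$ this is pulled back from the dualizing sheaf $\omega_X$. Call a pairing $\sF\otimes\sG\to\omega$ \emph{perfect} if its adjoint $\sG\to\iHom(\sF,\omega)$ is an equivalence. A pairing is the same thing as a map $\pr_{B!}(\sF\otimes\sG)\to\Sph$, or as a natural transformation $\Phi_\sF\Phi_\sG^t\to\id$.

\begin{lem}\label{lem-duality}
Let $\sF$ be suave. A pairing $\sF\otimes\sG\to\omega$ is perfect if and only if $\Phi_\sF\Phi_\sG^t\to\id$ is the counit of an adjunction. In that case $\sG$ is suave and the reversed pairing is perfect. Perfect pairings remain perfect under base change and under the direct images of lemma~\ref{lem-operations}(ii).
\end{lem}

\begin{proof}
The right adjoint of $\Phi_\sF$ has the form $\Phi^t_{\sG_0}$. Pairings with $\sG$ then correspond to maps $\sG\to\sG_0$, so $\sG_0=\iHom(\sF,\omega)$. This proves the first statement. Transposition turns the counit of $\Phi_\sF\dashv\Phi_\sG^t$ into a counit for $\Phi_\sG\dashv\Phi_\sF^t$, which proves the second. Base change along $b\co B'\to B$ composes the adjunction with $b^*\dashv b_*=(b^*)^t$. The statement about direct images is Verdier duality, the supports being compact.
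\end{proof}

Fix an open set $U\subset\RR^n$ and an invertible local system $\nu$ on $U$, and put $\zeta=\omega_U\otimes\nu$. For open $V\subset U$, lemma~\ref{lem-duality} shows that $\hom(\sF\otimes\sG,\zeta)$ is a perfect symmetric bilinear functor on $\sP(V,B)$. Base change is symmetric monoidal and preserves $\zeta$. So the associated quadratic and symmetric Poincar\'e categories are contravariant in $B$, and they are covariant for inclusions of the sets $V$.

\medskip
We need a way to recognize suave sheaves on $\RR^n$. Use the maximum norm. A \emph{box} is a product of bounded intervals, possibly degenerate. A sheaf is \emph{finite} if it lies in the stable subcategory generated by the $\Sph_Q$ for closed boxes $Q$. This subcategory contains $\Sph_Q$ for all boxes, and it is closed under $\sF\mapsto\sF_O$ when $O$ is a finite union of open boxes. Every sheaf is the sheafification of a presheaf on the open boxes, and so is a filtered colimit of finite sheaves.

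Let $T_\ep$ be convolution with the constant sheaf on $[-\ep,\ep]^n$. Restriction to the origin gives $t_\ep\co T_\ep\to\id$. The functor $T_\ep$ enlarges supports by at most $\ep$. It thickens closed boxes, so it preserves finite sheaves. We have $T_\delta T_\ep=T_{\delta+\ep}$, and under this identification $T_\delta t_\ep\simeq t_\ep T_\delta$ and $t_\delta t_\ep\simeq t_{\delta+\ep}$. Also $\colim_{\ep\to0}T_\ep=\id$. All of these are statements about the convolution kernels.

\begin{lem}\label{lem-criterion}
A compactly supported sheaf $\sF$ on $\RR^n$ is suave if and only if $t_\ep\co T_\ep\sF\to\sF$ factors through a finite sheaf for every $\ep>0$.
\end{lem}

\begin{proof}
Let $\sF$ be suave, with support $Z$. Convolution with $\sF$ is $(\Phi_\sF\otimes\id)\circ d^*$, where $d\co Z\times\RR^n\to\RR^n$ is the proper map $(z,x)\mapsto x-z$. So its right adjoint $R$ preserves colimits. Composition with $t_\ep$ factors as
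\[ \hom(\sF,\sG)=\Gamma_{\{0\}}(R\sG)\to\Gamma_c((-\ep,\ep)^n;R\sG)\to\Gamma_{[-\ep,\ep]^n}(R\sG)=\hom(T_\ep\sF,\sG). \]
The middle term preserves colimits in $\sG$. Write $\sG=\sF$ as a filtered colimit of finite sheaves and follow the identity map.

Conversely, let $Q_r$ be the open cube of radius $r$ about a point $x$. For $\ep<r$, inspection of stalks identifies $T_\ep\Sph_{Q_r}\to\Sph_{Q_r}$ with $\Sph_{Q_{r-\ep}}\to\Sph_{Q_r}$. As $T_\ep$ is its own transpose, $\Gamma_c(Q_r;-)$ takes $t_\ep$ to the map $\Gamma_c(Q_{r-\ep};\sF)\to\Gamma_c(Q_r;\sF)$. By hypothesis this factors through a finite spectrum. The right adjoint of $\Phi_\sF$ takes a spectrum $E$ to a sheaf whose stalk at $x$ is $\colim_{r\to0}\hom(\Gamma_c(Q_r;\sF),E)$. By these factorizations, the stalk preserves colimits in $E$.
\end{proof}

\begin{lem}\label{lem-homotopy}
The two restriction functors $\sP(V,B\times I)\to\sP(V,B)$ induce the same maps on all $K$-groups, including the negative ones, and on quadratic and symmetric $L$-groups. Hence $\sP(V)\to\sP(V,\Delta^q)$ induces equivalences on $\bK$, $\bL$ and $\bGW$.
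\end{lem}

\begin{proof}
Let $p$ be the projection along $I$. Each $\sA\in\sP(I)$ gives an exact functor $\sF\mapsto p_*(\sF\otimes\sA)$, by lemma~\ref{lem-operations}(i). By additivity its effect on $K$-groups depends only on $[\sA]\in K_0\sP(I)$. So for $K$-theory it suffices to show $[\Sph_{\{0\}}]=[\Sph_{\{1\}}]$.

Let $\sT=\bigoplus_J\Sph_J$, where $J$ runs through all dyadic intervals $[j2^{-i},(j+1)2^{-i})$ contained in $I$. We have $T_\ep\Sph_J=\Sph_{J-\ep}$, so $t_\ep$ is zero on the summands of length less than $\ep$. Thus $\sT$ is suave by lemma~\ref{lem-criterion}. Let $\sT'$ and $\sT''$ be the sums over the left halves and the right halves of the intervals $J$. There is a cofiber sequence $\sT'\to\sT\to\sT''$, and also $\sT=\Sph_{[0,1)}\oplus\sT'\oplus\sT''$. Therefore $[\Sph_{[0,1)}]=0$, that is, $[\Sph_{\{1\}}]=[\Sph_I]$. By symmetry $[\Sph_{\{0\}}]=[\Sph_I]$.

Now let $\sF$ be a Poincar\'e object, for any shift of $\zeta$, with restrictions $\sF_0$ and $\sF_1$. Since $p_*$ is lax symmetric monoidal and $p_*\zeta=\zeta$, the diagram $\sF_0\leftarrow p_*\sF\to\sF_1$ inherits a form. It is a cobordism if the induced pairing
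\[ p_*(\sF\otimes\Sph_{(0,1]})\otimes p_*(\sF\otimes\Sph_{[0,1)})\lra\zeta[-1] \]
between the fibers of the two arrows is perfect. In terms of lemma~\ref{lem-duality}, this pairing is the composite of two counits. One belongs to the form on $\sF$, the other to the perfect pairing $\Sph_{(0,1]}\otimes\Sph_{[0,1)}=\omega_I[-1]$. So it is a counit as well.

The last statement follows from a contraction of $\Delta^q$, and from (H1).
\end{proof}

\section{Excision and assembly}\label{sec-excision}
Let $a\co\Sh(V)\to\Loc(V)$ be the transpose of the inclusion of the local systems, so that
\[ \colim_V(a\sF\otimes\sL)=\Gamma_c(V;\sF\otimes\sL)\qquad\text{for }\sL\in\Loc(V). \]
The inclusion commutes coherently with pullbacks and external products. Hence $a$ commutes with the functors $g_!$ and with external products. Poincar\'e duality says that $a\zeta=\nu$. We obtain a map of symmetric bilinear functors, natural in $V$:
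\[ \hom(\sF\otimes\sG,\zeta)=\hom(\sF\boxtimes\sG,\Delta_!\zeta)\lra\hom(a\sF\boxtimes a\sG,\Delta_!\nu). \]
In this section all Poincar\'e structures are quadratic.

\begin{thm}\label{thm-assembly}
The functor $a$ restricts to a duality preserving functor $\sP(V)\to\Loc^f(V)$. Let $\bF$ be $\bK$, $\bL$ or $\bGW$, and let $C$ run through the convex open subsets of $V$. Then the maps
\[ \bF\sP(V)\longleftarrow\colim_C\bF\sP(C)\lra\colim_C\bF\Loc^f(C) \]
are equivalences. Thus $\bF(a)$ is the assembly map.
\end{thm}

Multiplying a suave sheaf by $\Sph_O$, for an open set $O$, can destroy suaveness. Lemma~\ref{lem-cut} provides a substitute for this operation. Call a sheaf \emph{$\ep$-small} if $t_\ep$ is null on it, and let $S_\ep$ be the cofiber of $t_\ep\co T_\ep\to\id$.

\begin{lem}\label{lem-small}
An extension of an $\ep$-small sheaf by a $\delta$-small sheaf is $(\delta+\ep)$-small. A sequential colimit of $\ep$-small sheaves is $2\ep$-small. Every sheaf $S_\ep\sG$ is $2\ep$-small.
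\end{lem}

\begin{proof}
On the extension, $t_\ep$ lifts to the $\delta$-small sheaf. By naturality the lift becomes null after composition with $t_\delta$. The second statement follows from the first, applied to the mapping telescope. For the third, $t_\ep\co T_\ep S_\ep\sG\to S_\ep\sG$ lifts to $\sG$ because $t_\ep T_\ep\simeq T_\ep t_\ep$. After composition with another $t_\ep$, the lift factors through $t_\ep\co T_\ep\sG\to\sG$, which becomes null in $S_\ep\sG$.
\end{proof}

\begin{lem}\label{lem-cut}
Let $\sF\in\sP(\RR^n)$, and let $Z$ be a compact subset of an open set $V$. There is a map $\sE\to\sF$ with $\sE\in\sP(V)$ such that every map $g\co\sA\to\sF$ from a sheaf $\sA$ supported in $Z$ factors through $\sE$.
\end{lem}

\begin{proof}
\emph{Step 1.} We construct $u\co\sF\to\sF'$, with fiber in $\sP(V)$, such that $ugt_\ep\simeq0$ for all such $g$ and all $\ep>0$.

Choose finite unions of open boxes $O_0\supset O_1\supset\cdots\supset Z$ with $\bar O_0\subset V$, and numbers $0<\ep_i\le2^{-i}$, such that $O_{i-1}$ contains the closed $\ep_i$-neighborhood of $\bar O_i$. Abbreviate $T_i=T_{\ep_i}$ and $S_i=S_{\ep_i}$. Tensoring the factorization of lemma~\ref{lem-criterion} with $\Sph_{O_{i-1}}$, we factor the evident map as
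\[ T_i(\sF_{O_i})\lra\sC_i\lra\sF_{O_{i-1}}, \]
where $\sC_i$ is finite and supported in $\bar O_{i-1}$.

We define $\sF\to\sF_1\to\sF_2\to\cdots$ so that $T_i(\sF_{O_i})\to\sF_i$ is null. Let $\sF_1$ be the cofiber of $\sC_1\to\sF$. Given $\sF_i$, extend the map $\sF_{O_i}\to\sF_i$ over $S_i(\sF_{O_i})$, and let $\sF_{i+1}$ be the cofiber of the composite
\[ S_i\sC_{i+1}\lra S_i(\sF_{O_i})\lra\sF_i. \]
Then $\sC_{i+1}\to\sF_{i+1}$ is null, so the induction continues. Put $\sF'=\colim\sF_i$. Every $g$ factors through every $\sF_{O_i}$, so $ugt_\ep\simeq0$.

The fiber $\sE'$ of $u$ is the colimit of the fibers $\sE_i$ of $\sF\to\sF_i$. These are finite and supported in $\bar O_0$, with $\sE_{i+1}/\sE_i=S_i\sC_{i+1}$. By lemma~\ref{lem-small}, $\sE'/\sE_i$ is $2^{3-i}$-small. So each $t_\ep\co T_\ep\sE'\to\sE'$ lifts to some $\sE_i$, and $\sE'$ is suave by lemma~\ref{lem-criterion}.

\emph{Step 2.} Choose a compact neighborhood $Z'$ of $Z$ in $V$. Apply step 1 twice, with $Z'$ in place of $Z$, to get $u\co\sF\to\sF'$ and $u'\co\sF'\to\sF''$. Let $\sE\in\sP(V)$ be the fiber of $u'u$. Write $\sA=\colim\sA_i$, where $\sA_i=T_{\delta_i}\sA$ is supported in $Z'$ and the $\delta_i$ decrease strictly to $0$. The map $ug$ is null on each $\sA_i$, so its class lies in $\lim^1[\Sigma\sA_i,\sF']$. The transition maps of the $\sA_i$ have the form $t_\ep$. Hence the homomorphisms $[\Sigma\sA_{i+1},\sF']\to[\Sigma\sA_i,\sF'']$ are zero, and $u'$ induces zero on $\lim^1$. So $u'ug\simeq0$.
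\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-assembly}]
Let $V=V_1\cup V_2$ be a union of open sets. We first show that
\begin{equation}\label{eqn-excision}
\sP(V_1)/\sP(V_1\cap V_2)\lra\sP(V)/\sP(V_2)
\end{equation}
becomes an equivalence after idempotent completion.

Let $\sF_1\in\sP(V_1)$ and $\sF_2\in\sP(V_2)$ have supports $Z_1$ and $Z_2$. Any map $\sF_1\to\sF_2$ factors through $(\sF_1)_{Z_2}$, which is supported in $Z_1\cap Z_2$. By lemma~\ref{lem-cut} it factors through an object of $\sP(V_1\cap V_2)$. By the calculus of fractions, \eqref{eqn-excision} is fully faithful.

Given $\sF\in\sP(V)$, choose an open set $O$ with compact closure in $V_1$ such that $\sF/\sF_O$ is supported in $V_2$. Factor $\sF_O\to\sF$ through some $\sE_1\in\sP(V_1)$. Then $\sF\to\sF/\sE_1$ factors through $\sF/\sF_O$, hence through some $\sE_2\in\sP(V_2)$. So $\sF$ is a retract of $\sF\times_{\sF/\sE_1}\sE_2$, an extension of $\sE_2$ by $\sE_1$. This proves the claim about \eqref{eqn-excision}. By compactness of supports, it also shows that the $\sP(C)$ generate $\sP(V)$ as a thick subcategory.

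Let $C$ be convex and nonempty, and trivialize $\nu$ on $C$. On $\sP(C)$ the functor $a$ is direct image to a point. It takes values in finite spectra and preserves duality, by lemmas~\ref{lem-operations} and~\ref{lem-duality}. A contraction of $C$ to a point $x$ is a map $h\co C\times I\to C\times I$ over $I$. It gives a duality preserving functor $h_!\pr_C^*\co\sP(C)\to\sP(C,I)$ whose two ends are $\id$ and $x_*a$. Also $ax_*=\id$. By lemma~\ref{lem-homotopy}, $a\co\sP(C)\to\Loc^f(C)$ induces isomorphisms on all $K$-groups and $L$-groups.

Nonconnective $K$-theory of $\sP(V)$ therefore satisfies Mayer--Vietoris. It also preserves directed unions and vanishes for $V=\emptyset$. So it is a cosheaf in $V$, and hence the colimit of its values on the sets $C$. The negative $K$-groups of $\Sph$ vanish \cite[\S9]{BGT}. Hence the negative $K$-groups of every $\sP(V)$ vanish, and $K_0\sP(V)$ is generated by the sheaves $x_*\Sph$.

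Now we use that a dense stable subcategory is determined by its subgroup of $K_0$ \cite{Th}. The vanishing of $K_{-1}$ shows that both sides of \eqref{eqn-excision} are already idempotent complete. So \eqref{eqn-excision} is an equivalence, and $\bL\sP(V)$ is a cosheaf by (H2). Then so is $\bGW\sP(V)$, by (H1). Finally, $a$ takes $\sP(V)$ to compact objects and preserves duality, because this holds on the generating subcategories $\sP(C)$. It lands in $\Loc^f(V)$ by the description of $K_0\sP(V)$.
\end{proof}

\section{Sheaves with vanishing assembly}\label{sec-kernel}
From now on $U$ is an open regular neighborhood of a finite simplicial complex $K\subset\RR^n$. Let $\bA\lpr$, $\bL\lpr$ and $\bE_0$ be the fibers of the maps that $a\co\sP(U)\to\Loc^f(U)$ induces on $\bK$ and on quadratic $\bL$ and $\bGW$. Define $\bE_j$ in the same way, using $\nu[-j]$. By theorem~\ref{thm-assembly} and (H3), these are the spectra of section~\ref{sec-outline}. The lower row of \eqref{eqn-ladder} comes from (H1). Since $K_0(a)$ is onto, $\bA\lpr$ is connective, and (H1) also gives an exact sequence
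\begin{equation}\label{eqn-pizero}
\pi_0\bA\lpr\xrightarrow{\ \hyp\ }\pi_0\bE_0\lra\pi_0\bL\lpr.
\end{equation}

Let $\sW(V,B)\subset\sP(V,B)$ consist of the $\sF$ for which $\Phi_\sF$ vanishes on local systems. Equivalently, $a\sF_b=0$ for every $b\in B$. This subcategory is closed under duality, by lemma~\ref{lem-duality} and theorem~\ref{thm-assembly}. The proof of lemma~\ref{lem-homotopy} only composes $\Phi_\sF$ with further functors, so that lemma holds for $\sW$ too.

\begin{lem}\label{lem-tate}
On $\sW(U)$ the quadratic and symmetric structures agree.
\end{lem}

\begin{proof}
This is Smith theory. Call a spectrum with $\ZZ/2$-action \emph{negligible} if it lies in the thick subcategory generated by the induced objects. Negligible spectra have negligible duals and trivial Tate constructions. Since $\hom(\sF\otimes\sF,\zeta)$ is dual to $\Gamma_c(U;\sF\otimes\sF\otimes\nu^{-1})$, it suffices to show that the latter is negligible for $\sF\in\sW(U)$.

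Up to a shift, $\nu^{-1}$ is the fiberwise suspension spectrum $\xi$ of a fibration of based spheres $S^d$. The equivariant diagonal $\xi\to\xi\otimes\xi$ has a locally constant cofiber, whose stalk $(S^d\wedge S^d)/S^d$ is negligible. Cover the support of $\sF$ by finitely many convex open sets. By Mayer--Vietoris, it is then enough to treat $\Gamma_c(U;\sG\otimes\sG)$ for $\sG=\sF\otimes\xi$. Since $\Gamma_c(U;\sG)=0$, this spectrum is the suspension of
\[ \Gamma_c(U\times U\smin\Delta;\,\sG\boxtimes\sG). \]
The complement of the diagonal is covered by the $n$ invariant open sets $\{x_i\ne y_i\}$. Each intersection of some of these is a disjoint union of two open sets, exchanged by the involution. Apply Mayer--Vietoris again.
\end{proof}

Give $\sW(U,\Delta^q)$ the symmetric structure. By lemmas~\ref{lem-homotopy} and~\ref{lem-tate} there are maps
\begin{equation}\label{eqn-receive}
|\bGW\sW(U,\Delta^\bullet)|\xleftarrow{\ \simeq\ }\bGW\sW(U)\lra\bE_0.
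\end{equation}
There are corresponding maps for the shifted and the metabolic categories, with targets $\bE_1$ and $\bA\lpr$. Together they form maps of the fiber sequences in (H1).

\section{The comparison map: Set-up}\label{sec-setup}
Write $M^\circ=M\smin\partial M$. A \emph{reference map} for a compact manifold $M$ is a homotopy equivalence $e\co M\to U$ together with a map $e_*\Sph_{M^\circ}\to\zeta$ whose adjoint $\Sph_{M^\circ}\to e^!\zeta$ is an equivalence. Since $e^!\zeta=\omega_M\otimes e^*\nu$, this identifies $e^*\nu$ with the normal fibration of $M$, normalized to have fiber $\Sph^{-m}$. Every $M$ has a reference map for suitable $K$ and $\nu$, because it has the homotopy type of a finite complex \cite{KS}. The projection $p\co M\times I\to M$ satisfies $p_*\Sph_{(M\times I)^\circ}=\Sph_{M^\circ}[-1]$. So $ep$ is a reference map for $M\times I$, with $\nu[-1]$ in place of $\nu$.

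\begin{con}\label{con-ladder}
For each reference map $e$ we construct a map of based homotopy fiber sequences \eqref{eqn-ladder}, with outer vertical maps $\varphi_{ep}$ and $\varphi_e$.
\end{con}

\begin{lem}\label{lem-composition}
For a structure $f\co N\to M$, the composite $ef$ is a reference map for $N$, and $\varphi_e(f\circ-)\simeq\varphi_e(f)+\varphi_{ef}(-)$ as maps on $\sS(N)$.
\end{lem}

\begin{prop}\label{prop-tau}
Let $m\ge5$. The map $\tau\co\sH(M)\to\Omega^\infty\bA\lpr$ is bijective on $\pi_0$. If all the maps $\Omega\sH(M\times I^j)\to\Omega\sH(M\times I^{j+1})$ are $k$-connected, then $\tau$ is bijective on $\pi_i$ for $i\le k$ and surjective for $i=k+1$.
\end{prop}

\begin{prop}\label{prop-surgery}
Let $m\ge5$. The image of $\pi_0\sS(M)\to\pi_0\bE_0\to\pi_0\bL\lpr$ is the kernel of the local degree. Two structures with the same image are $h$-cobordant.
\end{prop}

\begin{proof}[Proof of theorem~\ref{thm-main}, assuming \ref{con-ladder}--\ref{prop-surgery}]
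By proposition~\ref{prop-surgery}, the values of $\varphi=\varphi_e$ have local degree zero. Let $x\in\pi_0\bE_0$ have local degree zero. Choose $f\co N\to M$ with the same image as $x$ in $\pi_0\bL\lpr$. By \eqref{eqn-pizero} and proposition~\ref{prop-tau}, we have $x-\varphi(f)=\hyp\,\tau(W)$ for an $h$-cobordism $W$ on $N$. If $g\in\sS(N)$ is its top end, then $\varphi(fg)=x$ by lemma~\ref{lem-composition}. This proves surjectivity in (i). In particular $\pi_0\sS(N\times I)\to\pi_0\bE_1$ is onto, since the local degree for $N\times I$ is zero.

Suppose that $\varphi(f)=\varphi(f')$ in $\pi_0\bE_0$. By proposition~\ref{prop-surgery}, $f'$ is in the component of $fg$, where $g$ is the top end of an $h$-cobordism $W$ on $N$. Then $\hyp\,\tau(W)=0$ by lemma~\ref{lem-composition}. So $\tau(W)$ comes from $\pi_0\bE_1$, hence from $\pi_0\sS(N\times I)$. As $\tau$ is injective on $\pi_0$, the class of $W$ itself comes from $\pi_0\sS(N\times I)$. Thus $g$ is trivial, which proves (i).

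Composition with $f$ is a homotopy equivalence $\sS(N)\to\sS(M)$. By lemma~\ref{lem-composition} it suffices to prove (ii) at the base point of $\sS(N)$. Put $\sS_j=\sS(N\times I^j)$ and $\sH_j=\sH(N\times I^j)$. For $i\ge1$ there is a diagram with exact rows
\[
\minCDarrowwidth16pt
\begin{CD}
\pi_i\sS_{j+1}@>>>\pi_i\sH_j@>>>\pi_i\sS_j@>>>\pi_{i-1}\sS_{j+1}@>>>\pi_{i-1}\sH_j\\
@VVV @VVV @VVV @VVV @VVV\\
\pi_i\bE_{j+1}@>>>\pi_i\bA\lpr@>>>\pi_i\bE_j@>>>\pi_{i-1}\bE_{j+1}@>>>\pi_{i-1}\bA\lpr.
\end{CD}
\]
We use induction on $i$, for all $j\ge0$ at once. For $i=1$ the fourth vertical arrow is bijective by (i). Let $i\le k+1$. The second and fourth arrows are surjective and the fifth is injective, so the middle one is surjective. This holds for all $j$, so the first arrow is surjective too. If $i\le k$, the second and fourth arrows are injective, and therefore so is the middle one. Both chases are valid when the last two terms of the upper row are only pointed sets.
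\end{proof}

\section{The comparison map: Constructions}\label{sec-constructions}
Let $Y$ be a compact manifold and $B=\Delta^q$. A \emph{family} over $Y$ is a bundle $E\to B$ of compact manifolds of dimension $\dim Y$, together with a map $F\co E\to Y\times B$ over $B$. We require that $F^{-1}(\partial Y\times B)$ be the fiberwise boundary $\partial E$, and that $F$ be a homotopy equivalence of pairs on each fiber. Write $E^\circ=E\smin\partial E$. Factors $B$ are often suppressed.

Our model of $\sS(M)$ is the simplicial groupoid of families over $M$ which are homeomorphisms over $\partial M$. Its base point is the contractible subobject of homeomorphisms. Our model of $\sH(M)$ consists of the families over $M\times I$ which are homeomorphisms over $M\times0\cup\partial M\times I$ and which restrict over $M\times1$ to simplices of $\sS(M)$. By collars and isotopy extension, these models have the usual homotopy types, and restriction to $M\times1$ gives the standard fiber sequence in the upper row of \eqref{eqn-ladder}.

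\begin{lem}\label{lem-trace}
For a family $F$, the space of retractions $\tr\co F_*\Sph\to\Sph$ of the unit is contractible. The map $F_*\Sph_{E^\circ}\to\Sph_{Y^\circ}$ induced by $\tr$ is adjoint to an equivalence $\theta\co\Sph_{E^\circ}\to F^!\Sph_{Y^\circ}$.
\end{lem}

\begin{proof}
Let $\sC$ be the cofiber of the unit. Write $\omega_Y=o\otimes\Sph_{Y^\circ}$, with $o$ an invertible local system on $Y$. A homotopy equivalence induces an equivalence on cohomology with local coefficients, so $\pr_{B*}(\sC\otimes o)$ has zero stalks. By Verdier duality, $\hom(\sC,\Sph_{Y^\circ})=0$. The same argument on the boundary gives $\hom(\sC,\Sph_{\partial Y})=0$. So $\hom(\sC,\Sph)=0$, which proves the first statement.

The source and target of $\theta$ vanish on $\partial E$ and are locally equivalent to $\Sph$ on $E^\circ$. So $\theta$ has a degree on each component of $E^\circ$, defined up to sign. If a prime $\ell$ divided it, then $\theta\otimes H\mathbb F_\ell$ would vanish on that component. Then $\tr\otimes H\mathbb F_\ell$ would vanish over the corresponding component of $Y^\circ\times B$. This is impossible for a retraction.
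\end{proof}

The sheaf $F_*\Sph$ is a commutative algebra. Multiplication followed by $\tr$ is a symmetric form on it. Let $\sK_F$ be the fiber of $\tr$. The pairing between the unit summand and $\sK_F$ is the restriction of $\tr$ to $\sK_F$, which is canonically null. So there is an orthogonal splitting
\begin{equation}\label{eqn-split}
F_*\Sph=\Sph\perp\sK_F.
\end{equation}
If $F$ is a homeomorphism over a closed set $A\subset Y$, then $\sK_F$ vanishes on $A$, and its form lifts uniquely to one with values in $\Sph_{Y\smin A}$. By proper base change and the uniqueness of $\tr$, all this is coherently compatible with isomorphisms of families and with base change in $B$. For simplices of $\sH(M)$ it is compatible, for the same reasons, with restriction to $M\times1$.

Let $e$ be a reference map for $Y$. The sheaf $e_*\sK_F$ is suave by lemma~\ref{lem-operations}(iii). It lies in $\sW(U,B)$ because $F$ is a homotopy equivalence on fibers. Lemma~\ref{lem-trace} identifies $(eF)^!\zeta$ with $\Sph_{E^\circ}$. Hence $(eF)_*\Sph\otimes(eF)_*\Sph_{E^\circ}\to\zeta$ is perfect, by Verdier duality. So is its orthogonal summand
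\begin{equation}\label{eqn-lefschetz}
e_*\sK_F\otimes e_*\big((\sK_F)_{Y^\circ}\big)\lra\zeta.
\end{equation}

\begin{proof}[Details of construction~\ref{con-ladder}]
Let $f$ be a $q$-simplex of $\sS(M)$. Then $\sK_f$ vanishes on $\partial M$, and its form takes values in $\Sph_{M^\circ}$. Apply the lax symmetric monoidal functor $e_*$ and compose with $e_*\Sph_{M^\circ}\to\zeta$. By \eqref{eqn-lefschetz}, the result is a symmetric Poincar\'e object $e_*\sK_f$ of $\sW(U,\Delta^q)$. Realizing and using \eqref{eqn-receive}, we obtain $\varphi_e$.

Let $F$ be a $q$-simplex of $\sH(M)$ with top end $f$. The form on $\sK_F$ takes values in $\Sph_{M^\circ\times(0,1]}$. Consider the lax symmetric monoidal transformation from $p_*$ to restriction to $M\times1$. It takes $\sK_F$ and $\Sph_{M^\circ\times(0,1]}$ to the arrows
\[ p_*\sK_F\lra\sK_f\qquad\text{and}\qquad 0\lra\Sph_{M^\circ}. \]
So the form on $e_*\sK_f$ comes with a nullhomotopy of its pullback to $e_*p_*\sK_F$. The fiber of the first arrow is $p_*((\sK_F)_{(M\times I)^\circ})$. Thus \eqref{eqn-lefschetz}, for $Y=M\times I$ and the reference map $ep$, says that we have a Poincar\'e object of $\Met\sW(U,\Delta^q)$. Its boundary is $e_*\sK_f$. If $f$ is a homeomorphism, the boundary is zero, and we recover the object which defines $\varphi_{ep}(F)$. This gives the map of fiber sequences \eqref{eqn-ladder}. By (H1), the middle map $\tau$ sends $F$ to the object $e_*p_*\sK_F$, regarded as a point of $K$-theory.
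\end{proof}

\begin{proof}[Proof of lemma~\ref{lem-composition}]
By lemma~\ref{lem-trace}, $e_*f_*\Sph_{N^\circ}\to e_*\Sph_{M^\circ}\to\zeta$ makes $ef$ a reference map. For a simplex $g$ of $\sS(N)$, uniqueness gives $\tr_{fg}=\tr_f\circ f_*\tr_g$. Applying $f_*$ to \eqref{eqn-split} for $g$, we get $\sK_{fg}=\sK_f\perp f_*\sK_g$, naturally in $g$. Orthogonal sum induces addition in $\bGW$.
\end{proof}

\section{The comparison map: Proofs}\label{sec-proofs}
We begin by stating the stable parametrized $h$-cobordism theorem. For a simplicial set $X$, let $\sC(X)$ be the category of simplicial sets obtained from $X$ by attaching finitely many simplices. Let $\sR(X)$ be the variant with a retraction to $X$. For finite nonsingular $X$, let $\sD(X)\subset\sC(X)$ consist of the nonsingular objects. A superscript $h$ selects the objects into which $X$ includes by a weak equivalence. A prefix $s$ refers to the \emph{simple} maps, whose point inverses are contractible, and a prefix $h$ to the weak equivalences.

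For a compact polyhedron $P$, the simplicial category $s\widetilde\sE^h_\bullet(P)$ consists in degree $q$ of the compact PL Serre fibrations over $\Delta^q$ which contain $P\times\Delta^q$ as a fiberwise deformation retract. Its morphisms are the simple PL maps over $\Delta^q$ which fix $P\times\Delta^q$.
\begin{itemize}
\item[(W1)] For a compact PL manifold $M$ of dimension $\ge5$, the forgetful maps
\[ \sH(M\times I^j)\longleftarrow\sH^{PL}(M\times I^j)\lra s\widetilde\sE^h_\bullet(M\times I^j) \]
become equivalences in the colimit over $j$. See \cite{BL,KS} and \cite[\S1.1]{WJR}.
\item[(W2)] Let $X_0$ be a finite ordered simplicial complex and $X_0\to X$ a weak equivalence to a Kan complex. The evident maps
\[ s\widetilde\sE^h_\bullet(|X_0|)\longleftarrow s\sD^h(X_0)\lra s\sC^h(X^{\Delta^\bullet})\longleftarrow s\sR^h(X^{\Delta^\bullet}) \]
are equivalences on realizations. So is the map from the last term to $\Omega^\infty|\bK s\sR^h(X^{\Delta^\bullet})|$. See \cite[\S1.2]{WJR} and \cite[\S3.1]{Wal}.
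\item[(W3)] For each $q$ there is a cofiber sequence
\[ \bK s\sR^h(X^{\Delta^q})\lra\bK s\sR(X^{\Delta^q})\lra\bK h\sR(X^{\Delta^q}). \]
The last term is independent of $q$. For $q=0$, the fiberwise suspension spectrum functor identifies it with $\bK\Loc^f(X)$. After realization over $q$, the middle term is a homology theory in $X$, and the first term vanishes for contractible $X$. See \cite[\S\S3.2, 3.3]{Wal}.
\end{itemize}

\begin{proof}[Proof of proposition~\ref{prop-tau}]
Consider a pair $(Y,Y_0)$ over $\Delta^q$ of one of three kinds: a bundle of $h$-cobordisms with its bottom end; an object of $s\widetilde\sE^h_q(P)$; or $(|Y'|,|X^{\Delta^q}|)\times\Delta^q$ with $Y'\in\sC(X^{\Delta^q})$. For a map $g\co Y\to V\times\Delta^q$ over $\Delta^q$, put
\[ c(Y,g)=(g|_{Y\smin Y_0})_!\,\Sph. \]
This sheaf of relative cochains is suave by lemma~\ref{lem-operations}(iii). For the third kind, apply the lemma cell by cell. For the second kind, the graph embedding $Y\to Y\times\Delta^q$ is an acyclic inclusion of polyhedra, so the lifting property gives a retraction over $\Delta^q$.

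The sheaf $c(Y,g)$ is contravariant in $Y$. By proper base change it commutes with simplicial operators, and it takes proper maps with contractible point inverses to equivalences. The stalks of $\Phi_{c(Y,g)}(\sL)$ are the relative cochains of the fibers with coefficients in $\sL$. So $c(Y,g)$ lies in $\sW(V,\Delta^q)$ when $Y_0\to Y$ is a fiberwise homotopy equivalence. For a simplex $F$ of $\sH(M)$, restriction to the bottom end splits the unit of $(pF)_*\Sph$. Hence $\tau(F)$ is represented by $c(E,epF)$.

\emph{Step 1: retractive spaces.} Let $X$ be the singular complex of $V$. For an object of $\sR(X^{\Delta^q})$, retraction followed by evaluation provides a map $g$. The resulting contravariant functor $c$ is exact. Since $K$-theory is invariant under passage to opposite categories, we get a square of simplicial spectra
\[
\begin{CD}
\bK s\sR^h(X^{\Delta^\bullet})@>>>\bK s\sR(X^{\Delta^\bullet})\\
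@VVV @VVV\\
\bK\sW(V,\Delta^\bullet)@>>>\bK\sP(V,\Delta^\bullet).
\end{CD}
\]
The cofibers of the rows are homotopically constant, by (W3) and lemma~\ref{lem-homotopy}. So the map between them can be computed in degree $0$. There the lower cofiber maps to $\bK\Loc^f(V)$ by $a$. By the definition of $a$, the object $ac(Y,g)$ is the Spanier--Whitehead dual of the fiberwise suspension spectrum of $Y$. Thus the upper cofiber maps to $\bK\Loc^f(V)$ by an equivalence, and we have a map of fiber sequences
\[
\begin{CD}
|\bK s\sR^h(X^{\Delta^\bullet})|@>>>|\bK s\sR(X^{\Delta^\bullet})|@>>>\bK h\sR(X)\\
@VVV @VVV @VV\simeq V\\
\text{fiber of }\bK(a)@>>>\bK\sP(V)@>>>\bK\Loc^f(V).
\end{CD}
\]
For convex $V$ both left-hand terms vanish, so the middle arrow is an equivalence. It is a map of cosheaves, by (W3) and theorem~\ref{thm-assembly}, so it is always an equivalence. Taking $V=U$ and using (W2), we find that $c$ induces an equivalence $|s\sR^h(X^{\Delta^\bullet})|\to\Omega^\infty\bA\lpr$.

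\emph{Step 2: PL manifolds.} Suppose that $M=|X_0|$ is PL, and let $X_0\to X$ be adjoint to $e$. Each object in (W1) and (W2) gives a pair $(Y,Y_0)$ with a map $Y_0\to U$. Add to the data an extension of that map over $Y$. This does not change homotopy types. Indeed, on a chain of morphisms the extensions are determined by the last one, and $Y_0\cup Y|_{\partial\Delta^q}\to Y$ is an acyclic cofibration. So forgetting the extension is a trivial Kan fibration in each degree of the nerve.

Now $c$ maps all these spaces compatibly to $\Omega^\infty\bA\lpr$. By step 1 and (W2), it is an equivalence on $s\widetilde\sE^h_\bullet(M)$, and likewise for $M\times I^j$. It commutes with stabilization, because $Y\times I\to Y$ has contractible point inverses. By (W1), the map
\begin{equation}\label{eqn-stable}
\tau\co\colim_j\pi_i\sH(M\times I^j)\lra\pi_i\bA\lpr
\end{equation}
is bijective for all $i\ge0$.

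\emph{Step 3: topological manifolds.} Choose disk bundles $D$ and $D'$ over $M$ which represent the stable normal and tangent bundles, with $D\times_MD'\cong M\times I^r$ over $M$. The manifold $D$ is stably parallelizable, so it has a PL structure \cite{KS}. Pulling disk bundles back along the retractions of $h$-cobordisms gives maps
\[ \sH(M\times I^j)\lra\sH(D\times I^j)\lra\sH(M\times I^{r+j}). \]
The composite is iterated stabilization, up to a permutation of coordinates. Both maps commute with $\tau$, since disks are contractible. By step 2 for $D$, the second map shows that \eqref{eqn-stable} is surjective. Two classes with the same image under $\tau$ agree in $\sH(D\times I^j)$ for large $j$, hence also in $\sH(M\times I^{r+j})$. So \eqref{eqn-stable} is injective.

Finally, stabilization is bijective on $\pi_0\sH$ by the $s$-cobordism theorem. Under the hypothesis on $k$ it is bijective on $\pi_i\sH$ for $i\le k$ and surjective for $i=k+1$.
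\end{proof}

We turn to surgery theory. For a subcomplex $K'\subset K$, let $\sQ(K')$ be the category of sheaves of $H\ZZ$-modules on $K'$ which have perfect stalks and are constant on open simplices. Give it the quadratic structure of Verdier duality twisted by $\nu$. The duals of the stalks form a chain complex dissected over $K'$, and this identifies $\sQ(K')$ with Ranicki's category of $(\ZZ,K')$-module complexes with its chain duality; compare \cite{Wo}. Let $\sQ_0\subset\sQ(K)$ consist of the \emph{globally contractible} objects, those whose assembly over $\ZZ[\pi_1K]$ is acyclic. We quote the following from \cite[\S\S10, 14, 18, 25, Appendix~A]{Ra}, and from \cite{WW2} for (R2).
\begin{itemize}
\item[(R1)] $\bL\sQ(K)$ is the colimit of the $\bL\sQ(\sigma)$ over the closed simplices $\sigma$. Direct image from $\sigma$ to a point induces an equivalence on $\bL\sQ$.
\item[(R2)] Quadratic $L$-theory is unchanged along $\Sph[\Omega V]\to\ZZ[\Omega V]\to\ZZ[\pi_1V]$, for connected $V$.
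\item[(R3)] Let $e\co M\to K$ be a reference map, $m\ge5$, and let $f\co N\to M$ be a structure. After homotopies, $e$ and $ef$ are transverse to the dual cells of $K$, with preimages $M(\sigma)$ and $N(\sigma)$. The quadratic kernels of the maps $N(\sigma)\to M(\sigma)$ define a class $s(f)\in L_0(\sQ_0)$. Its symmetrization is the orthogonal complement of the dissected symmetric complex of $M$ in that of $N$. The invariant $s$ is a bijection from the $h$-cobordism classes of structures to the kernel of the local degree.
\end{itemize}

\begin{proof}[Proof of proposition~\ref{prop-surgery}]
We may assume that $M$ is connected. Sections~\ref{sec-suave}--\ref{sec-kernel} hold, with the same proofs, for sheaves of $H\ZZ$-modules. We mark that version by a subscript $\ZZ$. There are duality preserving functors, compatible with $a$,
\[ \sP(U)\lra\sP_\ZZ(U)\longleftarrow\sQ(K). \]
The first is an equivalence on $\bL$ by theorem~\ref{thm-assembly} and (R2). For the second, let $U_\sigma\subset U$ be the open $\ep$-neighborhood of $\sigma$, for a fixed small $\ep$. These sets are convex, and their homotopy colimit is equivalent to $U$. By theorem~\ref{thm-assembly} and (R1), $\bL\sQ(K)\to\bL\sP_\ZZ(U)$ is the colimit of the equivalences $\bL\sQ(\sigma)\to\bL\sP_\ZZ(U_\sigma)$.

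After dualizing source and target, $a\co\sQ(K)\to\Loc^f_\ZZ(U)$ is left Kan extension from the poset of simplices to its classifying space. It is therefore a Verdier projection. Its kernel is $\sQ_0$, by the Hurewicz theorem. So (H2) and (R2) show that the composite
\[ L_0(\sQ_0)\lra L_0(\sW_\ZZ(U))\lra\pi_0\bL\lpr \]
is an isomorphism. It respects the local degree, which is an edge homomorphism of the homology theories just identified. By (R3) it remains to show that $s(f)$ and $e_*\sK_f\otimes H\ZZ$ have the same class in the middle group. By lemma~\ref{lem-tate} it suffices to compare the symmetric forms.

Homotopies of $e$ and $f$ give Poincar\'e objects of $\sW_\ZZ(U,I)$. By lemma~\ref{lem-homotopy} they do not change our class, so we may assume that $e$ and $f$ are as in (R3). Put
\[ \bar M=\bigcup_\sigma M(\sigma)\times\sigma\ \subset\ M\times K, \]
and define $\bar N$ and $\bar f\co\bar N\to\bar M$ in the same way. Thus $\bar M$ is obtained by inserting collars along the faces of the dissection. Absorbing the collars gives homeomorphisms $\bar M\cong M$ and $\bar N\cong N$, compatible on the boundaries and homotopic to the projections. Under these, $\bar f$ is homotopic to $f$ relative to the boundary, and the projection $\bar e\co\bar M\to K$ is homotopic to $e$. So we may use $\bar e$ and $\bar f$.

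Over the interior of $\sigma$, the maps $\bar e$ and $\bar e\bar f$ are products with fibers $M(\sigma)$ and $N(\sigma)$. Hence $\bar e_*H\ZZ$ and $(\bar e\bar f)_*H\ZZ$ lie in $\sQ(K)$, and they are the dissected cochain complexes of $M$ and $N$. Our forms are given by the cup product, evaluated on the fundamental classes determined by the reference maps. These classes correspond under $f$, because $\tr$ is a retraction. So the forms are those of the dissected symmetric complexes, taken relative to the boundary if there is one. By \eqref{eqn-split}, $\bar e_*\sK_{\bar f}\otimes H\ZZ$ is the orthogonal complement of the first in the second. By (R3) this is the symmetrization of $s(f)$.
\end{proof}

\end{document}
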